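\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\ol}{\overline}
\newcommand{\lmd}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\proofend}{\hfill$\square$\par\vspace{2mm}}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}
\begin{document}
\title{Non-rational Moishezon twistor spaces on $n\mathbb{CP}^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
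We decide the rationality of every Moishezon twistor space on the connected sum of $n$ complex projective planes whose half-anticanonical system is at least a pencil. When $n\le 4$ this covers all Moishezon twistor spaces. Non-rational ones exist exactly when $n\ge4$, and they are recognized from the self-intersection numbers of the base curve of the pencil. In particular, the generic Moishezon twistor spaces on $4\mathbb{CP}^2$ are not rational.
\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the birational type of Moishezon twistor spaces. By Campana \cite{C91}, the base of such a space $Z$ is homeomorphic to $n\CP^2$ for some $n\ge0$. The threefold $Z$ is rationally connected and satisfies $H^3(Z,\ZZ)=0$, so neither the intermediate Jacobian nor the Artin--Mumford invariant distinguishes it from $\CP^3$. LeBrun's spaces \cite{LB91} are rational, as their equation shows, and Campana and Kreussler \cite{CK98} proved the same for their spaces. So it is natural to ask whether every Moishezon twistor space is rational. To our knowledge no counterexample has been given, and the question has not been decided for the spaces of double solid type studied by Honda \cite{Hon1,Hon2,Hon3}.

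The purpose of this article is to show that the answer is negative, and to locate the non-rational spaces. Let $F$ be the half-anticanonical bundle. If $n\ge4$ and $|F|$ is a pencil, its base locus is a cycle of rational curves. Extending the terminology of \cite{Hon2} to all $n$, we say that $Z$ is of type I if this cycle arises from a cycle of two $(-1)$-curves by blowing up conjugate pairs of nodes (Definition \ref{def:type}). We prove that {\em a Moishezon twistor space on $n\CP^2$ with $\dim|F|\ge1$ is non-rational if and only if it is of type I} (Theorem \ref{thm:main}). Such spaces exist for every $n\ge4$. For $n=4$ they are the generic Moishezon twistor spaces of \cite{Hon1}.

Our starting point is the central idea of \cite{Hon1,Hon2}, which goes back to \cite{KK92,P92} for $n=3$. Reducible anticanonical divisors force a double solid twistor space to have an equation of the form
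\begin{equation}\label{eq:solid}
w^2=Q^2-h_1h_2h_3h_4,
\end{equation}
with $Q$ quadratic and the $h_i$ linear. We use this equation in a different way. The substitution $w=Q+th_1h_2$ turns it into
\begin{equation}\label{eq:conic}
t^2h_1h_2+2tQ+h_3h_4=0,
\end{equation}
which makes $Z$ birational to a conic bundle over a rational surface. Cavenaghi, Katzarkov, Pomerleano and Zhang \cite{CKPZ} recently proved Shokurov's conjecture that a standard conic bundle with discriminant $\Delta$ is non-rational if $|2K+\Delta|\neq\emptyset$, and we rely on their theorem. Its hypothesis is not a formal consequence of \eqref{eq:solid}. For $n=4$ the discriminant has bidegree $(4,4)$ on $\CP^1\times\CP^1$, and one triple point could make $|2K+\Delta|$ empty after resolution. Our main work is to verify the hypothesis for every space of type I, with no genericity assumption. This is where the twistor lines enter.

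In Section \ref{s:F} we recall what is known about $|F|$. In Section \ref{s:lines} we follow the twistor lines through the real members of the pencil. Their classes satisfy a three-term recursion, and they determine the zeros and poles of the periods of the members. Periods of anticanonical cycles are due to Looijenga \cite{Lo81}, and the idea of varying them along $|F|$ is taken from Honda and Kreussler \cite{HK}.

In Section \ref{s:generic} we study the generic member of the pencil. It is rational over its field of definition unless $Z$ is of type I, and for type I we obtain the conic bundle \eqref{eq:conic}. In Section \ref{s:disc} we show by the intermediate value theorem that its discriminant has at least six real nodes, counted with multiplicity, and that six are enough. Section \ref{s:main} contains the main theorem. For $n\ge4$ the outcome is as follows.

\vspace{2mm}
\begin{center}
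\begin{tabular}{|c||c|c|c|c|}
\hline
$\dim|F|$ & 3 & 2 & 1 & 1\\ \hline
space & LeBrun & Campana--Kreussler & not of type I & type I\\ \hline
rational & yes & yes & yes & no\\ \hline
\end{tabular}
\end{center}
\vspace{2mm}

\noindent The first two columns were known. We do not treat the case $\dim|F|\le0$, which requires $n\ge5$, and we say nothing about stable rationality.

\vspace{2mm}
\noindent{\bf Notations.}
The real structure is written $\sigma$, and $\ol D=\sigma(D)$ for a divisor or a divisor class $D$. A Moishezon threefold is called rational if it is bimeromorphic to $\CP^3$. A root in the Picard group of a surface is a class of square $-2$ orthogonal to the canonical class.

\section{The fundamental system of the twistor spaces}\label{s:F}
We first recall two known results. Summaries are given in \cite[Section 1.1]{Hon3} and \cite[Section 3]{HK}.

\begin{proposition}\label{prop:large}
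{\em(\cite{P86,P92,KK92,Kr98,Kr99})} Let $Z$ be a Moishezon twistor space on $n\CP^2$.
(i) If $n\le3$, then $Z$ is $\CP^3$, the flag variety, a small resolution of a nodal intersection of two quadrics, or a LeBrun space, or it is bimeromorphic to a double cover \eqref{eq:solid} of $\CP^3$.
(ii) If $n=4$, then $\dim|F|\ge1$.
(iii) If $n\ge4$ and $\dim|F|\ge2$, then $Z$ is a LeBrun space or one of the spaces of \cite{CK98}.
\end{proposition}

From here to the end of Section \ref{s:disc}, $Z$ is a Moishezon twistor space on $n\CP^2$ with $n\ge4$ and $\dim|F|=1$. The members of $|F|$ are denoted by $S_\lmd$, $\lmd\in\CP^1$, and the real members form a circle.

\begin{proposition}\label{prop:pencil}
{\em(\cite{PP94,P92,Kr98,Kr99}; see also \cite[Section 2]{Hon2})}
\begin{enumerate}
\item[(i)] Every real irreducible member is a non-singular rational surface with $K^2=8-2n$ and big anticanonical class.
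\item[(ii)] The base locus of $|F|$ is a cycle $C=C_1+\dots+C_{2k}$ of smooth rational curves, with $C_{j+k}=\ol C_j$. It is an anticanonical curve on each non-singular member.
\item[(iii)] There are exactly $k$ reducible members $S_{\lmd_j}=S_j^++S_j^-$. Here $S_j^-=\sigma(S_j^+)$, and $S_j^+$ contains $C_{j+1},\dots,C_{j+k}$. The two components are non-singular. They meet transversally along a twistor line $L_j$, which passes through $C_j\cap C_{j+1}$ and its conjugate.
\item[(iv)] There is a morphism $S_j^+\to\CP^2$, composed of $n$ blowups, which is an isomorphism near $L_j$ and maps $L_j$ to a line.
\end{enumerate}
\end{proposition}

We let $j$ run over $\ZZ$, with $C_{j+2k}=C_j$, $\lmd_{j+k}=\lmd_j$ and $S^+_{j+k}=S_j^-$. The numbers $C_j^2=F\cdot C_j-2$ are the same in all non-singular members. By bigness, the intersection matrix of $C$ is not negative semi-definite. In particular $k\ge2$, because $k=1$ would give $C_1^2=2-n\le-2$.

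\begin{definition}\label{def:type}{\em
We say that $Z$ is of {\em type I} if, by successively contracting conjugate pairs of $(-1)$-curves in the cycle, $C$ can be reduced to a cycle $c+\ol c$ of two $(-1)$-curves.}
\end{definition}

In this case $k=n-2$. The self-intersection numbers are $(-3,-1,-3,-1)$ for $n=4$, which is type I in the sense of \cite{Hon2}. For $n=5$ they are $(-4,-1,-2,-4,-1,-2)$.

Spaces of type I exist for every $n\ge4$. For $n=4$ see \cite{Hon1}. For $n\ge5$, blow up $n-4$ successive conjugate pairs of nodes of the cycle $(-3,-1,-3,-1)$. Kreussler's existence theorem \cite{Kr99} says that every such pattern of blowups occurs for a real member $S\in|F|$ of some twistor space. Since $h^0(-K_S)=1$, we have $\dim|F|=1$. Since $-K_S$ is big, the space is Moishezon by \cite{HK}.

\section{Twistor lines in the real members of the pencil}\label{s:lines}
On each $C_j$ take a coordinate $z$ with $z=0$ at $C_j\cap C_{j+1}$ and $z=\infty$ at $C_{j-1}\cap C_j$, in such a way that $z\circ\sigma=\ol z$ on $C$. A line bundle of degree zero on every component is defined by a divisor $\sum n_qq$ of non-singular points of $C$. The number $\prod z(q)^{n_q}$ identifies the group of these bundles with $\CC^*$.

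If $S_\lmd$ is non-singular and $\beta\in\Pic S_\lmd$ is orthogonal to all $C_j$, we write $p_\lmd(\beta)\in\CC^*$ for the number attached to $\beta|_C$, and call it the {\em period}. It is holomorphic in $\lmd$ when $\beta$ is moved by parallel transport.

\subsection{Degeneration to a reducible member}

\begin{lemma}\label{lemma:deg}
For $\lmd\neq\lmd_j$ close to $\lmd_j$, the surface $S_\lmd$ is non-singular and has a birational morphism onto $\CP^1\times\CP^1$. The classes $\ell,\ell'$ of the rulings and the exceptional classes $e_1,\ol e_1,\dots,e_n,\ol e_n$ are single-valued around $\lmd_j$, and they have the following properties.
\begin{enumerate}
\item[(i)] The class $\ell$ has degree one on $C_j$ and $\ol C_j$, and degree zero on the other components. The same holds for $\ell'$ and $C_{j+1}$.
\item[(ii)] For some subset $J\subset\{1,\dots,n\}$,
$$C_{j+1}+\dots+C_{j+k}=\ell+\ell'-\sum_{i=1}^n e_i,\qquad \ol C_j=\ell'-\sum_{i\in J}e_i.$$
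\item[(iii)] If $\beta$ is orthogonal to all components of $C$, then $p_\lmd(\beta)$ is meromorphic at $\lmd_j$, of order $\beta\cdot(\ell'-\ell)$.
\item[(iv)] For real $\lmd$, $\sigma$ fixes $\ell,\ell'$ and exchanges $e_i$ with $\ol e_i$. On one side of $\lmd_j$ the real members of $|\ell|$ are twistor lines, and on the other side those of $|\ell'|$ are. In either case these lines form a circle and divide $S_\lmd$ into two halves. One half contains $e_1,\dots,e_n$, together with those of $C_{j+1},\dots,C_{j+k}$ which do not meet the lines.
\end{enumerate}
\end{lemma}

\proof
Consider the family of the surfaces $S_\lmd$ over a small disc around $\lmd_j$. The exceptional curves of $S_j^+\to\CP^2$ and their conjugates are disjoint from $L_j$, so they lie where the family is smooth. By the stability of $(-1)$-curves we may blow them down one after another in the family, compatibly with $\sigma$. The central fiber becomes a union of two planes along $L_j$. Let $e_i$ and $\ol e_i$ be the total exceptional divisors on the side of $S_j^+$ and of $S_j^-$ respectively.

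Adjunction gives $F|_{S_j^+}=2L_j-\sum e_i$. Hence the line bundle $\mathscr H=\mathscr O(S_j^+)\otimes\mathscr O(\sum e_i)$ restricts to the pullback of $\mathscr O(1)$ on both $S_j^+$ and $S_j^-$. So it embeds the blown-down family as a family of quadrics in $\CP^3$.

The half of $C$ lying in $S_j^+$ is a member of $|F|_{S_j^+}|$, and it meets $L_j$ at one point of $C_{j+1}$ and one point of $\ol C_j$. Thus these two curves become lines, and the other components are contracted. So the image of $C$ is a quadrilateral spanning $\CP^3$. Take coordinates $(\xi,\eta,\zeta_0,\zeta_1)$, holomorphic in $\lmd$, in which the images are
\begin{align*}
C_j&:\ \eta=\zeta_1=0,& C_{j+1}&:\ \xi=\zeta_1=0,\\
\ol C_j&:\ \xi=\zeta_0=0,& \ol C_{j+1}&:\ \eta=\zeta_0=0.
\end{align*}
The quadrics are $\xi\eta=\mu\zeta_0\zeta_1$, where $\mu=\mu(\lmd)$, and $S_j^+$ maps to $\{\xi=0\}$. The function $\mu$ has a simple zero at $\lmd_j$, because the total space is non-singular at a general point of $L_j$. The rulings are
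$$\ell:\ \xi=a\zeta_0,\ \ \eta=(\mu/a)\zeta_1,\qquad\quad \ell':\ \eta=a'\zeta_0,\ \ \xi=(\mu/a')\zeta_1 .$$
This gives (i). We have $\mathscr H=\ell+\ell'$, the divisor $S_j^+$ cuts out $C_{j+1}+\dots+C_{j+k}$, and $\ol C_j$ is disjoint from every $\ol e_i$. This gives (ii).

For (iii), put $m=\beta\cdot(\ell'-\ell)$. Then $\beta-m\ell$ is a combination of $\mathscr H$ and the exceptional classes, so it extends as a line bundle across $\lmd_j$. The line $a=1$ of the ruling $\ell$ meets $C_j$ at a point which stays away from the nodes. It meets $\ol C_j$ at $\eta/\zeta_1=\mu$, where $z$ equals $\mu$ times a unit. So $p_\lmd(\beta)$ is $\mu^m$ times a unit.

For (iv), note that $\sigma$ preserves $\mathscr H$ and has no fixed point on $L_j$. So we can normalize the coordinates so that for real $\lmd$
$$\sigma(\xi,\eta,\zeta_0,\zeta_1)=(\ol\eta,-\ol\xi,\ol\zeta_1,-\ol\zeta_0).$$
Then $\mu$ is real, and $\sigma$ acts on the rulings by $a\mapsto\mu/\ol a$ and $a'\mapsto-\mu/\ol{a'}$. The real lines are given by $|a|^2=\mu$ if $\mu>0$, and by $|a'|^2=-\mu$ if $\mu<0$. They are small real deformations of $L_j$ in $Z$, hence twistor lines.

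The centers of $e_1,\dots,e_n$ converge to points with $\xi=0$ and $\eta\neq0$. So at these centers $a=O(\mu)$, while $|a'|$ is bounded away from zero. For $\mu>0$ they therefore lie in the half containing the fiber $a=0$, which contains $C_{j+1},\dots,C_{j+k-1}$. For $\mu<0$ they lie in the half containing the fiber $a'=\infty$, which contains $C_{j+2},\dots,C_{j+k}$.
\proofend

\subsection{A recursion for the classes of twistor lines}
The points $\lmd_j$ cut the real circle into $k$ open arcs, over which $S_\lmd$ is non-singular. A twistor line in such a surface has self-intersection zero. So it has real deformations within the surface and into nearby real members, and these are twistor lines. Limits of twistor lines are twistor lines too, and distinct twistor lines are disjoint.

Starting from Lemma \ref{lemma:deg} (iv), it follows that over each arc the twistor lines in $S_\lmd$ have one constant class, and that they are exactly the real members of a ruling. By (i) and (iv) of the lemma, there is for each $j$ an arc $I_j$ from $\lmd_{j-1}$ to $\lmd_j$ whose twistor lines meet $C_j$ and $\ol C_j$.

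We unroll the circle to a line and transport Picard groups along it, passing each $\lmd_j$ on a small half-circle. By the lemma, this is independent of the choice of half-circles and commutes with $\sigma$. We obtain one lattice containing the classes $\ell_j$, $j\in\ZZ$, of the twistor lines over $I_j$. At $\lmd_j$ we have $(\ell,\ell')=(\ell_j,\ell_{j+1})$.

\begin{proposition}\label{prop:rec}
For every $j$ we have
$$\ell_{j-1}+\ell_{j+1}+C_j^2\,\ell_j=C_j+\ol C_j .$$
\end{proposition}

\proof
We work over $I_j$. Let $e_i$ and $e_i'$ be the classes given by Lemma \ref{lemma:deg} at $\lmd_j$ and at $\lmd_{j-1}$ respectively. The classes of square $-1$ and anticanonical degree one which are orthogonal to $\ell_j$ are
$$e_i,\quad \ell_j-e_i,\quad \ol e_i,\quad \ell_j-\ol e_i\qquad(1\le i\le n).$$
The classes $e_i$ and $\ell_j-e_i$ are effective, and together they make up a reducible fiber of $|\ell_j|$. A reducible fiber is never a twistor line, so it stays in the same half of $S_\lmd$ as $\lmd$ moves along $I_j$.

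By Lemma \ref{lemma:deg} (iv), all the $e_i$ and all the $e_i'$ lie in the half containing $C_{j+1},\dots,C_{j+k-1}$. The $e_i'$ are mutually orthogonal. So after renumbering there is a subset $J'$ such that $e_i'=\ell_j-e_i$ for $i\in J'$, and $e_i'=e_i$ otherwise.

Subtracting the first identity of Lemma \ref{lemma:deg} (ii) at $\lmd_j$ from the one at $\lmd_{j-1}$, we get
$$C_j-\ol C_j=\ell_{j-1}-\ell_{j+1}-\sum_{i\in J'}(\ell_j-2e_i).$$
The $\sigma$-invariant and anti-invariant parts of this equation are
$$\ell_{j-1}=\ell_{j+1}+\sum_{i\in J'}(\ell_j-e_i-\ol e_i),\qquad C_j-\ol C_j=\sum_{i\in J'}(e_i-\ol e_i).$$
Comparing the second with $\ol C_j=\ell_{j+1}-\sum_{i\in J}e_i$ gives $J'=J$. Hence $C_j^2=-|J|$, and
$$C_j+\ol C_j=2\ell_{j+1}-\sum_{i\in J}(e_i+\ol e_i)=\ell_{j-1}+\ell_{j+1}-|J|\,\ell_j .$$
\proofend

\section{The generic member of the pencil}\label{s:generic}
Put $\KK=\CC(\lmd)$. Blowing up $C$ turns $|F|$ into a fibration over $\CP^1$. As $Z$ is Moishezon, its generic fiber $S$ is a non-singular projective surface over $\KK$, with the same function field as $Z$. We identify $\Pic S_{\ol\KK}$ with the Picard group of a real non-singular member. The Galois group of $\KK$ acts on it by monodromy. Let $\Lambda$ be the lattice of $\sigma$-invariant classes which are orthogonal to all $C_j$.

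\begin{lemma}\label{lemma:V}
Let $V\subset\Pic S_{\ol\KK}\otimes\QQ$ be the subspace of Galois invariants. Then $V$ is spanned by the $C_j$ and the $\sigma$-anti-invariant classes, and there is an orthogonal decomposition
$$\Pic S_{\ol\KK}\otimes\QQ=V\oplus(\Lambda\otimes\QQ).$$
\end{lemma}

\proof
A multiple of an invariant class is represented by a divisor over $\KK$, whose closure gives a divisor on $Z$. So $V$ is spanned by the $C_j$ and the restrictions of classes on $Z$. We have
$$\Pic Z\otimes\QQ=\QQ F\oplus H^2(n\CP^2,\QQ),$$
and the second summand is anti-invariant under $D\mapsto\ol D$. Its restriction to $S_\lmd$ is injective, because $F\cdot\alpha^2\neq0$ for every non-zero $\alpha$ in it. The anti-invariant part of $\Pic S_\lmd$ has rank $n$ by Lemma \ref{lemma:deg}. This proves the first claim, and shows that $V^\perp=\Lambda\otimes\QQ$. As $V$ contains a class of positive square, the decomposition follows from the Hodge index theorem.
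\proofend

\subsection{The spaces which are not of type I}

\begin{proposition}\label{prop:rat}
If $Z$ is not of type I, then $S$ is rational over $\KK$. Hence $Z$ is rational.
\end{proposition}

\proof
The components of $C$ are projective lines over $\KK$. Contract conjugate pairs of $(-1)$-curves in the cycle until none is left or only two components remain. The resulting cycle is not negative semi-definite, and it is not a cycle of two $(-1)$-curves. So it has a component $c$ with $c^2\ge0$.

If at least four components remain, then $c$ and $\ol c$ are disjoint, and $c^2=0$ by the Hodge index theorem. Then $|c|$ is a ruling over $\KK$ and an adjacent component is a section. So $S$ is rational.

If two components remain, the contracted surface has $K^2=2c^2+4$. Its Picard group has rank $6-2c^2$, and the $\sigma$-invariant part has rank $4-c^2$. So $\Lambda$ has rank $3-c^2\le3$. A $\KK$-minimal model of $S$ has Picard number at most two over $\KK$. By Lemma \ref{lemma:V} its geometric Picard number is then at most five, so it satisfies $K^2\ge5$. It has a $\KK$-point, and is therefore rational by Iskovskikh's theorem \cite{Is96}.
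\proofend

\subsection{The spaces of type I}
Now let $Z$ be of type I. Let $T$ be the surface over $\KK$ obtained from $S$ by reducing $C$ to $c+\ol c$, and let $T_\lmd$ be the corresponding blowdown of $S_\lmd$. We regard $\Lambda$ as a sublattice of $\Pic T_{\ol\KK}$.

\begin{proposition}\label{prop:cb}
(i) $T$ is a del Pezzo surface of degree two.
(ii) $T$ has an equation \eqref{eq:solid} over $\KK$, and $t=(w-Q)/(h_1h_2)$ defines a conic bundle $T\to\mathbb P^1_\KK$. The fibers over $0$ and $\infty$ are pairs of lines defined over $\KK$, and $c$ lies over $\infty$.
(iii) There are four other singular fibers $g_a+g_a'$, $1\le a\le4$. For each $a$ some element of the Galois group exchanges $g_a$ and $g_a'$.
(iv) Put $\eps_a=(g_a-g_a')/2$. The roots in $\Lambda$ are the classes $\pm\eps_a\pm\eps_b$, $a\neq b$.
\end{proposition}

\proof
The class $-K_T=c+\ol c$ is nef, of square two, and positive on $c$ and $\ol c$. The sum of all $(-2)$-curves of $T_{\ol\KK}$ is Galois invariant and orthogonal to the cycle. Specializing to a general real $\lmd$ shows that it is also $\sigma$-invariant. It thus lies in $V\cap\Lambda=0$, which proves (i).

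Next, $\sigma$ acts on $K_T^\perp$ as an involution in the Weyl group of $E_7$, with three-dimensional $(-1)$-eigenspace. As for any involution in a Weyl group, this eigenspace is spanned by mutually orthogonal roots $r_1,r_2,r_3$. The class $c+K_T/2$ is anti-invariant, has square $-3/2$, and pairs integrally with the $r_i$. After changing signs we therefore have $2c=-K_T+r_1+r_2+r_3$. So the eight classes
$$\tfrac12(-K_T\pm r_1\pm r_2\pm r_3)$$
are lines on $T$, and by Lemma \ref{lemma:V} they are defined over $\KK$. For $n=4$ they are cut out by $C$ and by the components of the reducible anticanonical divisors found in \cite{Hon1}.

The four lines in which $r_1$ has the sign $+$ form two singular fibers of the conic bundle $|{-K_T}+r_1|$. Let $s_0$ and $s_1$ be their equations, with $s_0$ vanishing on $c$. Let $*$ denote the covering involution of the anticanonical map $T\to\mathbb P^2_\KK$. Then $s_0s_0^*=h_1h_2$ and $s_1s_1^*=h_3h_4$ for linear forms $h_i$. Write $s_1s_0^*=w-Q$, where $w^*=-w$ and $Q^*=Q$. We have $w\neq0$, since the divisor of $s_1s_0^*$ is not invariant. Multiplying by $s_1^*s_0=-w-Q$ gives \eqref{eq:solid}, and $t=s_1/s_0$. This proves (ii).

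As $K_T^2=2$, there are six singular fibers. The $\eps_a$ are mutually orthogonal of square $-1$. They are orthogonal to $K_T$ and to the four lines above, hence to $r_1,r_2,r_3$. So they form a basis of $\Lambda\otimes\QQ$. The classes $\pm\eps_a\pm\eps_b$ are integral and span a lattice $D_4$, whose dual has no further vectors of square $-2$. This gives (iv).

Finally, suppose that no Galois element exchanges $g_a$ and $g'_a$. Then the sum of the orbit of $\eps_a$ is a non-zero invariant element of $\Lambda\otimes\QQ$. This contradicts Lemma \ref{lemma:V}, and (iii) follows.
\proofend

Let $t_a$ be the image of $g_a$. Up to sign, the roots in $\Lambda$ fall into three orthogonal frames
\begin{gather*}
R_1=\{\eps_1\pm\eps_2,\ \eps_3\pm\eps_4\},\qquad R_2=\{\eps_1\pm\eps_3,\ \eps_2\pm\eps_4\},\\
R_3=\{\eps_1\pm\eps_4,\ \eps_2\pm\eps_3\}.
\end{gather*}
For $\nu=1,2,3$ we put
$$\Theta_\nu(\lmd)=\prod_{\beta\in R_\nu}\big(p_\lmd(\beta)-2+p_\lmd(\beta)^{-1}\big).$$

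\begin{lemma}\label{lemma:cross}
The squares of the cross-ratios of $t_1,t_2,t_3,t_4$ are the ratios $\Theta_\nu/\Theta_{\nu'}$, $\nu\neq\nu'$.
\end{lemma}

\proof
Fix a general $\lmd$. The curve $\ol c$ is a bisection of the conic bundle on $T_\lmd$, and both nodes of $c+\ol c$ lie over $\infty$. Cross-ratios are unaffected by an affine change of $t$. So we may suppose that $t=x+x^{-1}$ on $\ol c$, where $x$ is a constant multiple of the coordinate $z$.

The curves $g_a$ and $g_a'$ miss $c$, and they meet $\ol c$ at points $x_a$ and $x_a^{-1}$. From $\eps_a-\eps_b=g_a-g_b$ and $\eps_a+\eps_b=g_a-g_b'$ we get $p_\lmd(\eps_a\pm\eps_b)=x_ax_b^{\pm1}$. Moreover
$$(t_a-t_b)^2=\Big(\frac{x_a}{x_b}-2+\frac{x_b}{x_a}\Big)\Big(x_ax_b-2+\frac1{x_ax_b}\Big).$$
Hence $\Theta_1=(t_1-t_2)^2(t_3-t_4)^2$, and similarly for $\Theta_2$ and $\Theta_3$.
\proofend

\section{Analysis of the discriminant curve}\label{s:disc}
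We keep assuming that $Z$ is of type I. The monodromy around every real point $\lmd_0$ is trivial, by Proposition \ref{prop:pencil} (i) and Lemma \ref{lemma:deg}. So the curves $g_a,g_a'$ are defined over $\CC(\!(\lmd-\lmd_0)\!)$. Let $\delta(\lmd_0)\ge0$ be the largest order at $\lmd_0$ of a cross-ratio of $t_1,\dots,t_4$. By Lemma \ref{lemma:cross},
\begin{equation}\label{eq:delta}
\delta(\lmd_0)=\frac12\max_{\nu,\nu'}\ \ord_{\lmd_0}(\Theta_\nu/\Theta_{\nu'}).
\end{equation}

\subsection{Real nodes of the discriminant}

\begin{proposition}\label{prop:six}
The sum of $\delta(\lmd_0)$ over all real points $\lmd_0$ is at least six.
\end{proposition}

\proof
Let $u_j$ be the orthogonal projection of $\ell_j$ to $\Lambda\otimes\QQ$. Proposition \ref{prop:rec} and Lemma \ref{lemma:deg} (iii) give, for $\beta\in\Lambda$,
\begin{align}
u_{j-1}+u_{j+1}&=-C_j^2\,u_j,\label{eq:rec}\\
\ord_{\lmd_j}p_\lmd(\beta)&=\beta\cdot(u_{j+1}-u_j).\label{eq:ord}
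\end{align}

We first determine the $u_j$. Number the components so that $C_0$ is the strict transform of $c$. Then $\ell_0$ comes from $T$ and has degree one on $c$ and $\ol c$. So $u_0=\ell_0+K_T$, and this is a root. For the same reason $u_k$ and $u_{-k}$ are roots.

If $C_j^2=-1$, then $u_j=u_{j-1}+u_{j+1}$. Deleting the terms $u_{j+mk}$, $m\in\ZZ$, leaves a sequence which satisfies \eqref{eq:rec} for the contracted cycle. Repeating this we reach
$$u_{-k}+u_k=u_0,$$
and hence $u_0\cdot u_k=-1$. The Weyl group of $D_4$ is transitive on such pairs of roots and preserves each frame. So we may assume that $u_0=\eps_1+\eps_2$ and $u_k=\eps_1+\eps_3$.

Write $u_j=a_ju_0+b_ju_k$. The vectors $v_j=(a_j,b_j)$, $0\le j\le k$, arise from $(1,0),(0,1)$ by repeatedly inserting the sum of two neighbors. As $k\ge2$, at least one insertion is made. Adjacent vectors form a basis of $\ZZ^2$. Up to sign, the four roots of each frame take the following values on $au_0+bu_k$:
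\begin{equation}\label{eq:table}
\begin{array}{c|cccc}
R_1& b& b& b& 2a+b\\
R_2& a& a& a& a+2b\\
R_3& a+b& a+b& a+b& a-b
\end{array}
\end{equation}
So for each $j$ the roots of one frame pair evenly with $u_j$, and all other roots pair oddly.

Next we show that for $\lmd\in I_j$ and $\beta\in\Lambda$,
\begin{equation}\label{eq:sign}
(-1)^{\beta\cdot u_j}\,p_\lmd(\beta)>0 .
\end{equation}
The $\sigma$-invariant classes are generated by $\ell_j$, $\ell_{j+1}$ and the $e_i+\ol e_i$. If $\beta\cdot\ell_j$ is even, then $\beta=m\ell_j+\gamma+\ol\gamma$ for some integer $m$ and class $\gamma$. A twistor line meets $C$ in two conjugate points, so $\beta|_C$ is defined by a divisor of the form $D+\ol D$. Its period is the square of an absolute value, which proves \eqref{eq:sign} in this case.

Applying this to $2\beta$ shows that $p_\lmd(\beta)$ is always real. By \eqref{eq:ord}, the sign of the left side of \eqref{eq:sign} does not depend on $j$. It is positive, because $\beta$ pairs evenly with at least one of $u_{-k},u_0,u_k$.

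Suppose now that $\beta$ is a root, that $\beta\cdot u_j$ is even, and that the sequence $(\beta\cdot u_i)_{i\in\ZZ}$ has a strict local extremum at $i=j$. By \eqref{eq:ord} and \eqref{eq:sign}, $p_\lmd(\beta)$ is positive on $I_j$, tends to $0$ at one end, and tends to $\infty$ at the other. So it takes the value $1$ at some $\lmd_0\in I_j$. There the corresponding factor of $\Theta_\nu$ vanishes to order at least two. The remaining factors are holomorphic, and the other two products do not vanish, by \eqref{eq:sign}. By \eqref{eq:delta}, each such root (up to sign) therefore contributes at least one to the sum of $\delta$ over $I_j$.

We can now count.

(a) {\em The arc $I_0$ contributes at least one.} We have $u_{\pm1}=u_{\pm k}+m_\pm u_0$ with $m_\pm\ge1$. So the root $\beta=-u_0$ takes the value $2$ on $u_0$, and the values $2m_\pm+1\ge3$ on $u_{\pm1}$.

(b) {\em Another arc contributes at least three.} Let $v_j=v_{j-1}+v_{j+1}$, $0<j<k$, be the vector inserted last. One of the functions $b$, $a$, $a+b$ is even at $v_j$; call it $\varphi$. Its values at $v_{j-1}$ and $v_{j+1}$ are non-negative and have an even sum. They are not both even, as these two vectors form a basis. So both are odd and positive, and $\varphi$ has a strict local maximum at $v_j$. By \eqref{eq:table}, $\varphi$ is given by three roots.

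(c) {\em The points $\lmd_0,\dots,\lmd_{k-1}$ under the reducible members contribute at least two.} For $0\le j<k$ we have $v_{j+1}-v_j=\pm(a,b)$ with $a,b\ge0$, not both zero. Suppose $a\ge b$. For a meromorphic function $p$ we have $\ord(p-2+p^{-1})\ge-|\ord p|$, with equality if $\ord p\neq0$. So \eqref{eq:ord} and \eqref{eq:table} give
$$\ord_{\lmd_j}\Theta_1\ge-(2a+4b),\qquad \ord_{\lmd_j}\Theta_2=-(4a+2b).$$
Hence $\delta(\lmd_j)\ge a-b$. The case $b\ge a$ is symmetric, and in both cases
$$\delta(\lmd_j)\ge\big|(a_{j+1}-b_{j+1})-(a_j-b_j)\big|.$$
Since $a_j-b_j$ goes from $1$ at $j=0$ to $-1$ at $j=k$, the sum of these is at least two.

Adding (a), (b) and (c) proves the proposition.
\proofend

\subsection{A standard model of the conic bundle}
A conic bundle $X\to\Sigma$ is called standard if $X$ and $\Sigma$ are non-singular and projective, the morphism is flat, and the relative Picard number is one.

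\begin{proposition}\label{prop:eff}
If $Z$ is of type I, it is bimeromorphic to a standard conic bundle over a rational surface $\Sigma$ whose discriminant $\Delta$ satisfies $|2K_\Sigma+\Delta|\neq\emptyset$.
\end{proposition}

\proof
Let $\theta$ be the Brauer class over $\CC(\lmd,t)$ of the generic conic of Proposition \ref{prop:cb}. We consider non-singular projective models $\Sigma$ of this field on which $\lmd$ is a morphism. On each of them we write $\Delta$ for the ramification curve of $\theta$.

On every component of $\Delta$ the residue of $\theta$ is a non-trivial double cover, which is unbranched over the non-singular points of $\Delta$ \cite{AM72}. So if $\Delta$ is nodal, adjunction gives
\begin{equation}\label{eq:adj}
(K_\Sigma+\Delta)\cdot E\ge0\quad\text{for every component $E$ of $\Delta$.}
\end{equation}
By Proposition \ref{prop:cb}, the horizontal part of $\Delta$ is given by $t_1,\dots,t_4$. Hence $2K_\Sigma+\Delta$ has degree zero on the class $\phi$ of a fiber of $\lmd$.

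We begin with $\CP^1\times\CP^1$ and modify the fibers over the finitely many real points $\lmd_0$ with $\delta(\lmd_0)>0$. Over the field $\CC(\!(\lmd-\lmd_0)\!)$ all residues of $\theta$ are trivial, and the Brauer group of this field is zero. By Faddeev's exact sequence, $\theta$ becomes trivial over $\CC(\!(\lmd-\lmd_0)\!)(t)$. So no curve over $\lmd_0$ belongs to $\Delta$, on any model. Near $\lmd_0$, the curve $\Delta$ thus consists of four sections.

If three of the sections pass through one point, an elementary transformation at that point lowers the sum of their mutual intersection numbers. So we may assume that this does not happen. The sum then equals $\delta(\lmd_0)$, and we separate the sections by $\delta(\lmd_0)$ blowups at double points of $\Delta$. The class $2K+\Delta$ is pulled back under these blowups. The new fiber has $\delta(\lmd_0)+1$ components, and $2K+\Delta$ has degree zero on each of them.

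In the remaining fibers we blow up until $\Delta$ is nodal. Suppose that a component $E$ of a fiber satisfies $(2K+\Delta)\cdot E<0$. Then the fiber is reducible, so $E^2<0$. There are two cases.
\begin{itemize}
\item If $E\not\subset\Delta$, then $E$ is a $(-1)$-curve with $\Delta\cdot E\le1$.
\item If $E\subset\Delta$, then \eqref{eq:adj} shows that $E$ is a $(-1)$-curve which meets the rest of $\Delta$ in exactly two points.
\end{itemize}
In both cases $\Delta$ remains nodal when $E$ is contracted. After finitely many contractions, $2K+\Delta$ has degree zero on every component of every fiber. So on the resulting surface $\Sigma$,
$$2K_\Sigma+\Delta\sim d\phi\quad\text{for some }d\in\ZZ .$$

The fibers constructed over the real points were not touched by these contractions. So Proposition \ref{prop:six} gives $K_\Sigma^2\le8-6=2$. Summing \eqref{eq:adj} over the components of $\Delta$, we find
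$$0\le\Delta\cdot(K_\Sigma+\Delta)=(d\phi-2K_\Sigma)\cdot(d\phi-K_\Sigma)=6d+2K_\Sigma^2\le6d+4 .$$
Hence $d\ge0$, and $2K_\Sigma+\Delta$ is effective.

Finally, by Sarkisov's theorem (\cite{Sa82}; see also \cite[Section 3]{Pr18}), the conic bundle has a standard model over an iterated blowup of $\Sigma$. Its discriminant is the ramification curve of $\theta$. Blowing up a point of multiplicity $m\le2$ on $\Delta$ keeps $\Delta$ nodal. It adds $2-m$ or $3-m$ times the exceptional curve to the pullback of $2K+\Delta$. So this class remains effective.
\proofend

\section{Rationality of the twistor spaces}\label{s:main}
We use the following result, conjectured by Shokurov \cite{Sh83}. Its proof rests on the theory of Hodge atoms of Katzarkov, Kontsevich, Pantev and Yu \cite{KKPY}.

\begin{theorem}\label{thm:CKPZ}
{\em(\cite[Theorem A]{CKPZ})} Let $X\to\Sigma$ be a standard conic bundle over a non-singular complex projective rational surface, with discriminant $\Delta$. If $|2K_\Sigma+\Delta|\neq\emptyset$, then $X$ is not rational.
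\end{theorem}

We can now state the main result.

\begin{theorem}\label{thm:main}
Let $Z$ be a Moishezon twistor space on $n\CP^2$. If $n\ge5$, assume that $\dim|F|\ge1$.
\begin{enumerate}
\item[(i)] If $n\ge4$, $\dim|F|=1$ and $Z$ is of type I, then $Z$ is unirational but not rational.
\item[(ii)] In all other cases $Z$ is rational.
\end{enumerate}
In particular, $n\CP^2$ carries a non-rational Moishezon twistor space if and only if $n\ge4$.
\end{theorem}

\proof
In case (i), $Z$ is not rational by Proposition \ref{prop:eff} and Theorem \ref{thm:CKPZ}. The conic bundle $T\to\mathbb P^1_\KK$ acquires a section after base change to its bisection $\ol c\simeq\mathbb P^1_\KK$. So $Z$ is unirational.

For (ii), the case $n\ge4$, $\dim|F|=1$ is Proposition \ref{prop:rat}. The other cases are listed in Proposition \ref{prop:large}. The flag variety and a nodal intersection of two quadrics are rational. A LeBrun space is bimeromorphic to a conic bundle with a section over $\CP^1\times\CP^1$ \cite{LB91}, so it is rational. The spaces of Campana and Kreussler are rational by \cite{CK98}. A double cover \eqref{eq:solid} of $\CP^3$ is birational, by \eqref{eq:conic}, to a family of quadric surfaces over the $t$-line, and is rational by Tsen's theorem.

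The last assertion follows from the existence of spaces of type I, recalled in Section \ref{s:F}.
\proofend

\begin{corollary}
A Moishezon twistor space on $4\CP^2$ is non-rational if and only if $|F|$ is a pencil whose base curve has self-intersection numbers $(-3,-1,-3,-1)$. Among the four types of double solids in \cite{Hon2}, those of type I are non-rational and those of types II, III and IV are rational.
\end{corollary}

\begin{remark}{\em
The spaces of types II, III and IV are limits of spaces of type I \cite[Section 2]{Hon2}. So rationality is not preserved under small deformations of twistor spaces, even when all the spaces involved are Moishezon.}
\end{remark}

\end{document}
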